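\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cg}{{\langle g\rangle}}
\newcommand{\Trg}{\Tr_{\cg}}
\newcommand{\hM}{\widehat M}
\newcommand{\hD}{\widehat D}
\newcommand{\hS}{\widehat S}
\newcommand{\hL}{\widehat\triangle}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\begin{document}
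\title[Delocalized $L^2$-invariants without a gap]{Delocalized $L^2$-Invariants without a Spectral Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Lott's conjecture that the delocalized $L^2$-Betti numbers, analytic torsion and eta invariant of a closed odd-dimensional hyperbolic manifold exist for every Riemannian metric and do not depend on the metric. The same numbers are obtained from any closed Riemannian manifold of the same oriented homotopy type. For general Gromov-hyperbolic groups, we prove convergence under a bound on the spectral density, in place of a spectral gap.
\end{abstract}
\maketitle

\section{Introduction}

Let $M_0$ be a closed hyperbolic manifold of dimension $2n+1\ge3$. By Mostow rigidity, the length of the closed geodesic in a given free homotopy class is determined by the homotopy type of $M_0$. It is natural to look for an analytic formula which produces this length from an arbitrary Riemannian metric.

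A candidate was proposed by Lott \cite{Lott}. To a closed Riemannian manifold and a nontrivial conjugacy class $\cg$ of its fundamental group, he attached delocalized $L^2$-Betti numbers, a delocalized $L^2$-analytic torsion and a delocalized $L^2$-eta invariant. Using work of Fried \cite{Fried} and Millson \cite{Millson}, he computed them for the hyperbolic metric on $M_0$, and found that the torsion determines the marked length spectrum. The definitions involve large-time limits whose existence is unclear for other metrics. Lott conjectured that on $M_0$ the invariants exist for all metrics and are independent of the metric \cite[Conjecture 1]{Lott}.

For infinite conjugacy classes, the convergence results known to us are of the following kinds.

\noindent
1. The lifted operator has a spectral gap at zero, and either the conjugacy class has polynomial growth \cite{Lott,PS1,XY} or the group is Gromov-hyperbolic. The hyperbolic case was stated in \cite{Lott}, and its proof was completed by Puschnigg \cite{Puschnigg}.

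\noindent
2. The gap is large compared with the growth rate of the conjugacy class. This is due to Chen, Wang, Xie and Yu \cite{CWXY}.

\noindent
3. A pointwise bound on the heat kernel outweighs the growth of the conjugacy class. Under this hypothesis Hochs and Saratchandran \cite{HS} prove that the torsion converges and is metric-independent.

\noindent
4. The traces can be computed by harmonic analysis, as for locally symmetric metrics \cite{Fried,Millson,MS,Li} and for the mapping tori of \cite{Lott}.

\noindent
Without a gap the delocalized eta invariant can diverge, as shown by Piazza and Schick \cite{PS2}. None of these results covers a general metric on $M_0$. There the nontrivial conjugacy classes grow exponentially, while the middle-degree heat kernel decays on the diagonal only like $t^{-1/2}$.

In this paper we prove the conjecture. More generally, we show that the invariants exist for every closed Riemannian manifold which is oriented homotopy equivalent to $M_0$, and that they equal those of $M_0$. Such a manifold need not admit a hyperbolic structure. For an arbitrary Gromov-hyperbolic group, we show that the gap condition can be replaced by a bound $O(\lambda^\alpha)$, $\alpha>1$, on the spectral density. The manifold $M_0$ has $\alpha=1$ and needs a further argument.

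There are two main steps. We first bound the delocalized trace by weighted operator norms of the resolvent. Here we commute the resolvent with functions that are Lipschitz up to the boundary at infinity. Schatten class estimates for commutators with such functions are familiar in noncommutative geometry; see \cite{EN}. We then show that at low energy, a $\pi_1(M_0)$-periodic operator on hyperbolic space is close to a scalar. This follows from exponential mixing on the frame bundle of $M_0$. The statement is suggested by homogenization at a spectral threshold \cite{BS}, and by the theorem of Cowling and Steger \cite{CS} on restrictions of unitary representations to lattices. To pass between smooth structures we use Lipschitz homeomorphisms, following Sullivan \cite{Sullivan} and Teleman \cite{Teleman}.

Section \ref{statements} contains the definitions and the results. The proofs occupy Sections \ref{sloc}--\ref{smain}, and Section \ref{examples} gives examples.

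\section{Definitions and Statements of Results}\label{statements}

Closed manifolds are assumed to be smooth, connected and oriented. Let $M$ be a closed Riemannian manifold and let $\hM$ be a connected normal $\Gamma$-cover, with $\Gamma$ acting on the left. Let $\cF$ be a bounded Borel fundamental domain. A hat denotes the lift of a differential operator to $\hM$; we omit it for bundle endomorphisms. Fix $g\in\Gamma$ with $g\ne e$. For a $\Gamma$-invariant operator $T$ with smooth kernel, put
\begin{equation}
\Trg(T)=\sum_{\gamma\in\cg}\int_{\cF}\tr T(\gamma x,x)\,d\vol(x).
\end{equation}
Let $D$ be a first-order self-adjoint elliptic differential operator on a Hermitian bundle over $M$. If $T$ is the product of $e^{-t\hD^2}$ and an invariant differential operator, then the sum converges absolutely, by finite propagation speed \cite{CGT}.

\begin{definition}[\cite{Lott}]
Let $\triangle_p$ be the Laplacian on $p$-forms. Put
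\[
\cT_\cg(t)=\sum_p(-1)^p\,p\,\Trg\big(e^{-t\hL_p}\big),\qquad
\eta_\cg(s)=\Trg\big(\hD e^{-s^2\hD^2}\big).
\]
The delocalized $L^2$-invariants are the following quantities, provided that they converge:
\begin{align}
b_{p,\cg}(M)&=\lim_{t\to\infty}\Trg\big(e^{-t\hL_p}\big),\\
\cT_\cg(M)&=-\int_0^\infty\big(\cT_\cg(t)-(1-e^{-t})\cT_\cg(\infty)\big)\frac{dt}t,\label{tor}\\
\eta_\cg(D)&=\frac2{\sqrt\pi}\int_0^\infty\eta_\cg(s)\,ds.\label{eta}
\end{align}
\end{definition}

Suppose that $\dim M=2n+1$. Put $\tau=i^{n+1}(-1)^{p(p+1)/2}*$ on $p$-forms. This is a self-adjoint involution with $d^*=\tau d\tau$. The operator $\tau d+d\tau$ commutes with $\tau$ and has square $\triangle$. Its restriction to even forms is the tangential signature operator of \cite{APS}, and $\tau$ identifies this with its restriction to odd forms. We may therefore define the signature operator as
\begin{equation}
S=\tau d+d\tau\quad\text{on}\quad E=\bigoplus_{p\,\equiv\, n+1\ (2)}\Lambda^pT^*M\otimes\C .
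\end{equation}
As in Lott's treatment of hyperbolic manifolds, $\eta_\cg(M)$ means $\eta_\cg(S)$.

The next two propositions are our main results.

\begin{proposition}\label{main}
Let $M_0$ be a closed hyperbolic manifold of dimension $2n+1\ge3$. Let $M$ be any closed Riemannian manifold with an orientation-preserving homotopy equivalence $M\to M_0$. Use it to identify $\Gamma=\pi_1(M)$ with $\pi_1(M_0)$, let $\hM$ be the universal cover and let $D=S$. For every $g\ne e$ the following hold.

\noindent
1. There is a $\delta>0$ such that $\Trg(e^{-t\hL_p})=O(t^{-\delta})$ for all $p$ as $t\to\infty$, and $\eta_\cg(s)=O(s^{-1-\delta})$ as $s\to\infty$. The numbers $b_{p,\cg}(M)$ vanish, and (\ref{tor}) and (\ref{eta}) converge absolutely.

\noindent
2. $\cT_\cg(M)=\cT_\cg(M_0)$ and $\eta_\cg(M)=\eta_\cg(M_0)$.
\end{proposition}

Lott's conjecture is the case in which $M\to M_0$ is a diffeomorphism. Let the closed geodesic of $M_0$ in the class $\cg$ have length $l$, multiplicity $k$ and holonomy $m\in SO(2n)$. Together with the computation in \cite{Lott}, Proposition \ref{main} gives
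\begin{equation}
\cT_\cg(M)=\frac{e^{-nl}}{k\det(I-e^{-l}m)}\sum_{j=0}^{2n}(-1)^je^{-l|n-j|}\Tr(\Lambda^jm).
\end{equation}
For high powers of $g$ the terms with $j\ne n$ in the sum tend to zero, and the powers of $m$ accumulate at $I$. Hence for every metric on $M$,
\begin{equation}
l=-\frac1n\limsup_{j\to\infty}\frac1j\ln\big|\cT_{\langle g^j\rangle}(M)\big|.
\end{equation}

Let $\Tr_\Gamma(T)=\Tr(1_\cF T1_\cF)$ be the von Neumann trace on $\Gamma$-invariant operators. Put $\|T\|_{\Gamma,q}=(\Tr_\Gamma|T|^q)^{1/q}$ and $\cN_D(\lambda)=\Tr_\Gamma 1_{[-\lambda,\lambda]}(\hD)$.

\begin{proposition}\label{density}
Let $\Gamma$ be Gromov-hyperbolic. Suppose that $\cN_D(\lambda)=O(\lambda^\alpha)$ as $\lambda\to0$, for some $\alpha>1$. For every $g\ne e$ the following hold.

\noindent
1. The integral (\ref{eta}) converges absolutely. As $s\to\infty$ we have $\eta_\cg(s)=O(s^{-\beta})$ for all $\beta<\min(\alpha,2)$.

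\noindent
2. Suppose that $\dim M$ is odd and $D=S$. Then $b_{p,\cg}(M)=0$ for all $p$, and (\ref{tor}) converges absolutely. If $M'$ is any closed Riemannian manifold with an orientation-preserving homeomorphism $M'\to M$, then the invariants of $M'$ for the pulled-back cover exist and equal those of $M$.
\end{proposition}

The hypothesis of Proposition \ref{density} allows zero to be in the continuous spectrum of $\hD$. Unlike the gap condition in \cite{Lott}, it does not allow an $L^2$-kernel.

Both propositions follow from three statements about resolvents. Fix a closed Riemannian manifold $(M_0,h_0)$, not necessarily hyperbolic, and a connected normal $\Gamma$-cover $X$, where $\Gamma$ is Gromov-hyperbolic. Choose $o\in X$ and put $r(x)=\dist(o,x)$. Let $(x|y)=\frac12(r(x)+r(y)-\dist(x,y))$ be the Gromov product. Let $\varrho$ be the path metric on $X$ with length element $e^{-ar}ds$. We fix $a>0$ so small that
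\begin{equation}\label{floyd}
C^{-1}\varrho(x,y)\le e^{-a(x|y)}\min(1,\dist(x,y))\le C\varrho(x,y)
\end{equation}
for some $C$ and all $x,y$. This is possible by \cite[Chapter 4]{BHK}. Put
\[
w=e^{-ar/4},\qquad \Sigma=\{z\in\C\setminus\{0\}:|\operatorname{Im}z|\ge\tfrac12|\operatorname{Re}z|\}.
\]
For $z\in\Sigma$ and $\lambda\in\R$, the numbers $|\lambda-z|$ and $|\lambda|+|z|$ are uniformly comparable. We write $\|\cdot\|_q$ for the ordinary Schatten norms.

\begin{definition}
A $\Lambda$-copy of $M_0$ is a closed Riemannian manifold $M$ with an orientation-preserving $\Lambda$-bi-Lipschitz homeomorphism $M\to M_0$. We let $\hM$ be the pullback of $X$, and regard functions on $X$ as functions on $\hM$. An operator $D$ on $M$ is $\Lambda$-bounded if its principal symbol has norm at most $\Lambda$ on unit covectors and $\|(D+i)^{-1}\|_{\dim M+1}\le\Lambda$.

Put $R=R(z)=(\hD-z)^{-1}$. Given $C_1>0$ and $\delta\in(0,1]$, we say that $D$ is $(C_1,\delta)$-regular if
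\begin{equation}\label{reg}
\|wRw\|\le C_1\big(1+\big|\ln|z|\big|\big),\qquad \|wRARw\|\le C_1\|A\|\,|z|^{\delta-1}
\end{equation}
for all $z\in\Sigma$ with $|z|\le1$ and all smooth bundle endomorphisms $A$ on $M$.
\end{definition}

We recall some facts about a $\Lambda$-copy $M$. The homeomorphism identifies the $L^2$-forms on $M$ with those on $M_0$, and likewise on the covers. This identification commutes with $d$, taken with its maximal domain \cite{Teleman}. The metric of $M$ becomes a measurable metric $h$ on $M_0$, and
\begin{equation}\label{B}
\langle u,v\rangle_h=\langle Bu,v\rangle_{h_0},\qquad *_h=*_{h_0}B.
\end{equation}
Here $B$ is a positive measurable degree-preserving bundle endomorphism, with $\|B^{\pm1}\|\le C(\Lambda)$. Thus the quotients $\|du\|/\dist(u,\Ker d)$ change by a bounded factor, and the reduced $L^2$-cohomology does not change. By the min-max principle, the eigenvalues of the Laplacians of $M$ and $M_0$ are comparable. In odd dimensions it follows from Weyl's law on $M_0$ that $S_M$ is $\Lambda'$-bounded, where $\Lambda'$ depends only on $M_0$ and $\Lambda$. The same principle on the covers \cite{GS} gives
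\begin{equation}\label{GS}
\cN_{S_M}(\lambda)\le\cN_{S_{M_0}}(C(\Lambda)\lambda).
\end{equation}

\begin{proposition}\label{loc}
Let $D$ be a $\Lambda$-bounded, $(C_1,\delta)$-regular operator on a $\Lambda$-copy of $M_0$. Let $0<\delta'<\delta$. Then for all $s>0$, $j\in\{0,1\}$ and smooth bundle endomorphisms $A$,
\begin{equation}\label{decay}
\Big|\Trg\big(A\,(s\hD)^je^{-s^2\hD^2}\big)\Big|\le C\|A\|\min(s,s^{-\delta'}).
\end{equation}
The constant $C$ depends only on the fixed data $(M_0,h_0,X,o,a,g)$ and on $\Lambda$, $C_1$, $\delta$ and $\delta'$.
\end{proposition}

If $\dim M_0$ is odd, we call $X$ \emph{uniformly regular} if for each $\Lambda$ there are $C_1$ and $\delta$ such that the signature operator of every $\Lambda$-copy of $M_0$ is $(C_1,\delta)$-regular.

\begin{proposition}\label{res}
If $M_0$ is a closed hyperbolic manifold of dimension $2n+1\ge3$, then its universal cover is uniformly regular.
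\end{proposition}

\begin{proposition}\label{inv}
Suppose that $X$ is uniformly regular and let $M$ be a $\Lambda$-copy of $M_0$. Then $b_{p,\cg}(M)=0$ for all $p$, the integrals (\ref{tor}) and (\ref{eta}) converge absolutely for $D=S$, and $\cT_\cg(M)=\cT_\cg(M_0)$ and $\eta_\cg(M)=\eta_\cg(M_0)$.
\end{proposition}

In the proofs, $C$ denotes a constant which may change from line to line. It depends only on the fixed data, on $\Lambda$ and on the constants in the hypotheses.

\section{Proof of Proposition \ref{loc}}\label{sloc}

Every point of $X$ is within $\varrho$-distance $e^{-a\ell}/a$ of the compact ball $\{r\le\ell\}$. Hence $(X,\varrho)$ is totally bounded. A $\varrho$-Lipschitz function $\phi$ is bounded and satisfies $|d\phi|\le Cw^4$. Each element of $\Gamma$ is bi-Lipschitz for $\varrho$. Let $\Gamma_g$ be the centralizer of $g$.

\begin{lemma}\label{cutoff}
There are finitely many nonnegative $\varrho$-Lipschitz functions $\chi_i$, with supports $X_i$, such that $\varrho(X_i,gX_i)>0$ and
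\[
\sum_i\sum_{\gamma\in\Gamma_g}\chi_i(\gamma x)=1\quad\text{for all }x\in X.
\]
\end{lemma}

\begin{proof}
Given $x$, consider a geodesic triangle with vertices $o,x,gx$. Let $m$ be the midpoint of $[x,gx]$. Let $y\in[o,x]$ and $y'\in[o,gx]$ be the points at distance $(x|gx)$ from $o$. Since triangles are thin and $|r(x)-r(gx)|\le r(go)$, both $y$ and $y'$ are within distance $C$ of $m$. In particular,
\begin{equation}\label{mid}
|(x|gx)-r(m)|\le C.
\end{equation}
For $\gamma\in\Gamma_g$, this also applies to the point $\gamma x$ and the midpoint $\gamma m$.

The geodesics $[o,gx]$ and $g[o,x]$ have a common endpoint and start at distance $r(go)$ from each other. Thinness gives $\dist(y',gy)\le C$, and so $\dist(y,gy)\le C$. Choose $\beta\in\Gamma$ with $\dist(y,\beta o)\le C$. Then $\beta^{-1}g\beta$ lies in a fixed finite set, so $\beta$ lies in one of finitely many fixed cosets $\Gamma_g\beta_j$. Thus $r(\gamma m)\le C$ for some $\gamma\in\Gamma_g$. The displacement of $g$ is at least twice the injectivity radius of $M_0$. By (\ref{floyd}) and (\ref{mid}), there is a $c>0$ such that every $\Gamma_g$-orbit contains a point with $\varrho(x,gx)\ge2c$.

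Put $\psi(x)=\max(\varrho(x,gx)-c,0)$. This function is $\varrho$-Lipschitz. If $\gamma\in\Gamma_g$ and both $x$ and $\gamma x$ lie in $\supp\psi$, then (\ref{floyd}) and (\ref{mid}) bound $r(m)$ and $r(\gamma m)$. So $\gamma$ lies in a fixed finite set $I\subset\Gamma_g$. It follows that
\[
\chi=\frac{\psi}{\sum_{\gamma\in\Gamma_g}\psi\circ\gamma}=\frac{\psi}{\max\big(c,\sum_{\gamma\in I}\psi\circ\gamma\big)}
\]
is $\varrho$-Lipschitz. Its $\Gamma_g$-translates add up to one. We obtain the $\chi_i$ by multiplying $\chi$ by a finite $\varrho$-Lipschitz partition of unity whose supports have $\varrho$-diameter at most $c/2$. For $x,x'\in X_i$ we then have $\varrho(x',gx)\ge\varrho(x,gx)-c/2\ge c/2$.
\end{proof}

Fix an integer $q\ge\dim M+1$ with $\sum_{\gamma\in\Gamma}w(\gamma o)^q<\infty$, and put $N=q+1$. Domains of operators carry the graph norm.

\begin{lemma}\label{schatten}
Multiplication by $w$, as a map $\Dom(\hD)\to L^2$, has Schatten $q$-norm at most $C$. For all $z\in\Sigma$,
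\begin{equation}\label{sq}
\|w^2Rw^2\|_q\le C(1+\|wRw\|).
\end{equation}
\end{lemma}

\begin{proof}
Choose finitely many smooth functions $\psi_j$ on $M_0$, supported in small balls, with $\sum\psi_j^2=1$. Let $\psi_{j,\gamma}$, $\gamma\in\Gamma$, be their lifts. Multiplication by $w$ is the composite
\[
\Dom(\hD)\longrightarrow\bigoplus_{j,\gamma}\Dom(D)\longrightarrow\bigoplus_{j,\gamma}L^2(M)\longrightarrow L^2(\hM).
\]
The first map is $u\mapsto(\psi_{j,\gamma}u)$. The second is the sum of the inclusions multiplied by $w(\gamma o)$. The third is $(v_{j,\gamma})\mapsto\sum w(\gamma o)^{-1}w\,\psi_{j,\gamma}v_{j,\gamma}$. The first and third have norm at most $C$. The $q$-th power of the $q$-norm of the second is $\sum_{j,\gamma}w(\gamma o)^q\|(D+i)^{-1}\|_q^q\le C$.

Next, $\hD wRw^2=w^3+zwRw^2+[\hD,w]Rw^2$ and $|[\hD,w]|\le Cw$. So $wRw^2:L^2\to\Dom(\hD)$ has norm at most $C(1+(1+|z|)\|wRw\|)$. As $\|zR\|\le C$ on $\Sigma$, this gives (\ref{sq}).
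\end{proof}

Fix $i$. Taking functions of $\varrho(\cdot,X_i)$, choose $\varrho$-Lipschitz functions $\phi_1,\dots,\phi_{N+1}$ which vanish on $gX_i$, with $\phi_1=1$ on $X_i$ and $\phi_{j+1}=1$ on $\supp\phi_j$. The bundle endomorphisms $V_j=w^{-4}[\hD,\phi_j]$ have norm at most $C$. For any $\varrho$-Lipschitz $\phi$,
\begin{equation}\label{comm}
R\phi=\phi R-R[\hD,\phi]R.
\end{equation}
We have $\chi_i=\phi_1\chi_i$ and $[\hD,\phi_j]=\phi_{j+1}[\hD,\phi_j]$. Applying (\ref{comm}) successively to $\phi_1,\dots,\phi_{N+1}$ gives
\begin{equation}\label{factor}
1_{gX_i}R\chi_i=(-1)^{N+1}1_{gX_i}Rw^2\,Y_i\,w^2R\chi_i,
\end{equation}
where
\begin{equation}\label{Y}
Y_i=V_{N+1}(w^2Rw^2)V_N\cdots(w^2Rw^2)V_1.
\end{equation}
By Lemma \ref{schatten} and H\"older's inequality, $\|Y_i\|_1\le C(1+\|wRw\|)^N$. In particular (\ref{factor}) is of trace class.

Let $U$ be the unitary operator $(Uu)(x)=u(gx)$. It commutes with $A$ and $R$, and $U1_{gX_i}=1_{X_i}U$. Define
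\[
\Theta(z)=\sum_i\Tr\big(UA1_{gX_i}R(z)\chi_i\big).
\]
By (\ref{factor}) and cyclicity of the trace,
\begin{equation}\label{theta}
\Theta(z)=(-1)^{N+1}\sum_i\Tr\big(Y_i\,w^2R\chi_iARUw^2\big).
\end{equation}
The operator $w^{-1}Uw^2$ is bounded. By (\ref{comm}) with $\phi=\chi_i$,
\[
\|wR\chi_iARw\|\le C(1+\|wRw\|)\,\|wRARw\|.
\]
Therefore
\begin{equation}
|\Theta(z)|\le C(1+\|wRw\|)^{N+1}\|wRARw\|.
\end{equation}
We use (\ref{reg}) when $|z|\le1$, and $\|R\|\le C/|z|$ when $|z|\ge1$. The result is
\begin{equation}\label{thetabound}
|\Theta(z)|\le C\|A\|\min\big(|z|^{\delta'-1},|z|^{-2}\big),\qquad z\in\Sigma.
\end{equation}

Put $f(\zeta)=\zeta^je^{-\zeta^2}$. Let $\mathcal C\subset\Sigma$ be the positively oriented boundary of $\{|\operatorname{Im}\zeta|<1+\frac12|\operatorname{Re}\zeta|\}$. On $\mathcal C$ we have $|\zeta|\ge1$, and $f$ has Gaussian decay. Cauchy's formula reads
\[
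f(s\hD)=-\frac1{2\pi i\,s}\int_{\mathcal C}f(\zeta)R(\zeta/s)\,d\zeta.
\]
After multiplication by $UA1_{gX_i}$ on the left and by $\chi_i$ on the right, the integral converges in trace norm. The trace of the resulting operator is the absolutely convergent integral
\[
\int_{\hM}\chi_i(x)\tr\big(Af(s\hD)\big)(gx,x)\,d\vol(x),
\]
as one sees by compressing to an exhausting sequence of compact sets. By Lemma \ref{cutoff}, the sum of these integrals is the integral of $\tr(Af(s\hD))(gx,x)$ over $\Gamma_g\backslash\hM$. This equals $\Trg(Af(s\hD))$. Thus
\begin{equation}\label{contour}
\Trg\big(Af(s\hD)\big)=-\frac1{2\pi i\,s}\int_{\mathcal C}f(\zeta)\,\Theta(\zeta/s)\,d\zeta.
\end{equation}
The two bounds in (\ref{thetabound}) give the two bounds in (\ref{decay}).\qed

\section{Proof of Proposition \ref{res}}

The first lemma holds for every Gromov-hyperbolic $\Gamma$, and for sections of any Hermitian bundle lifted from a $\Lambda$-copy. For a bounded $\Gamma$-invariant operator $T$, put
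\[
\|T\|_*=\inf\{\|T_1\|_{\Gamma,2}+\|T_2\|:T=T_1+T_2\},
\]
where $T_1$ and $T_2$ are bounded and $\Gamma$-invariant. For invariant operators we have $\|T'TT''\|_*\le\|T'\|\,\|T\|_*\|T''\|$.

\begin{lemma}\label{RD}
We have $\|Tw^{1/2}\|+\|w^{1/2}T\|\le C\|T\|_*$ and $\|wTw\|\le C\|T\|_{\Gamma,1}$.
\end{lemma}

\begin{proof}
Hyperbolic groups have the rapid decay property \cite{Jol,Harpe}: there are $C$ and $k$ such that $\|\phi*t\|_{l^2}\le C\|(1+|\cdot|)^k\phi\|_{l^2}\|t\|_{l^2}$, where $|\cdot|$ is word length. Given a section $u$, put $t(\gamma)=\|1_{\gamma\cF}T1_\cF\|$ and $\phi(\gamma)=\|1_{\gamma\cF}w^{1/2}u\|$. Then $\|t\|_{l^2}\le\|T\|_{\Gamma,2}$ and $\|1_{\gamma\cF}Tw^{1/2}u\|\le(\phi*t)(\gamma)$. As $w$ decays exponentially, $\|Tw^{1/2}\|\le C\|T\|_{\Gamma,2}$. This and its adjoint give the first claim. For the second, use the polar decomposition to write $T$ as a product of two operators whose $\|\cdot\|_{\Gamma,2}$-norms are $\|T\|_{\Gamma,1}^{1/2}$.
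\end{proof}

Now let $X=G/K$ be hyperbolic space, with $G=SO_0(2n+1,1)$ and $K$ the stabilizer of $o$. For $x\in G$ put $|x|=r(xo)$. Normalize Haar measure so that it projects to the volume of $X$. Unless stated otherwise, norms in the rest of this section refer to the hyperbolic metric $h_0$. By (\ref{B}), it is enough to prove (\ref{reg}) in these norms.

Let $\cZ$ be the space of closed $L^2$-forms of degree $n+1$ on $X$ and let $\Pi$ be the orthogonal projection onto $\cZ$. The signature operator of $h_0$ restricts to the self-adjoint operator $Q=d\tau_{h_0}$ on $\cZ$. Operators on $\cZ$ are extended by zero on $\cZ^\perp$. Put $P_\mu=1_{[-\mu,\mu]}(Q)$. We regard $(n+1)$-forms as $K$-equivariant functions from $G$ to $V=\Lambda^{n+1}\C^{2n+1}$, and kernels as $\End(V)$-valued functions on $G\times G$. We need three known facts.

\medskip\noindent
\textbf{(F1)} There are no nonzero $L^2$-harmonic forms on $X$, and $\hL_p\ge1$ for $p\notin\{n,n+1\}$ \cite{Donnelly}.

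\medskip\noindent
\textbf{(F2)} Every bounded $G$-invariant operator on $\cZ$ is a bounded Borel function of $Q$. The spectrum of $Q$ is absolutely continuous. If $f$ is bounded and supported in $[-1,1]$, then $f(Q)$ has kernel $\int f(\lambda)e_\lambda(x^{-1}y)\,d\lambda$. Here $e_\lambda(x)$ is smooth, $\tr e_\lambda(1)$ is a positive constant times $\prod_{j=1}^n(\lambda^2+j^2)$, and
\begin{equation}\label{sph}
|e_\lambda(x)|+|\partial_\lambda e_\lambda(x)|\le C(1+|x|)^2e^{-n|x|},\qquad|\lambda|\le1.
\end{equation}

This is a consequence of the Plancherel theorem for forms \cite{CH,Pedon}, as follows. That theorem writes $\cZ$ as a multiplicity-free direct integral, over $\lambda\in\R$, of the principal series representations induced from $\Lambda^n_+\C^{2n}\otimes e^{i\lambda}$, with the density just stated. These representations are irreducible and pairwise inequivalent. The first-order operator $Q$ acts on them by an affine function of $\lambda$ with square $\lambda^2$, which we may take to be $\lambda$. The function $e_\lambda(x)$ is the density times an Eisenstein integral $\int_Ke^{-(n+i\lambda)t(xk)}\omega(x,k)\,dk$. Here $\omega$ is bounded and independent of $\lambda$, and $t$ is the Iwasawa projection, so $|t(xk)|\le|x|$. Thus (\ref{sph}) follows from Harish-Chandra's bound $\int_Ke^{-nt(xk)}dk\le C(1+|x|)e^{-n|x|}$.

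\medskip\noindent
\textbf{(F3)} The action of $G$ on $\Gamma\backslash G$ is exponentially mixing \cite[Section 2.4]{KM}. That is, there are $\kappa>0$ and an integer $\nu$ such that for smooth functions $F,F'$ of mean zero and all $y\in G$,
\[
\Big|\int_{\Gamma\backslash G}F(x)\overline{F'(xy)}\,dx\Big|\le Ce^{-\kappa|y|}\|F\|_{C^\nu}\|F'\|_{C^\nu}.
\]

By (F2), $\Tr_\Gamma P_\mu$ is comparable to $\mu$ for $0<\mu\le1$.

An operator has \emph{propagation at most $\ell$} if it enlarges supports by at most the distance $\ell$. We call a $\Gamma$-invariant operator $T$ on $L^2\Omega^{n+1}(X)$ \emph{quasilocal} if there are $C_0,b_0>0$ with the following property: $\|T\|\le C_0$, and for each $\ell\ge1$ there is a $\Gamma$-invariant $T_\ell$ of propagation at most $\ell$ with $\|T-T_\ell\|\le C_0e^{-b_0\ell}$. Bounded invariant bundle endomorphisms are quasilocal. Sums and products of quasilocal operators are quasilocal, with constants controlled by those of the terms. In the next two lemmas, the constants and exponents depend on the quasilocal operators only through $C_0$ and $b_0$.

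\begin{lemma}\label{average}
Let $T$ be quasilocal. Then the limit
\[
c(T)=\lim_{\mu\to0}\frac{\Tr_\Gamma(P_\mu TP_\mu)}{\Tr_\Gamma P_\mu}
\]
exists, and there is a $\delta_0\in(0,\frac12]$ such that
\begin{equation}\label{av}
\|P_\mu TP_\mu-c(T)P_\mu\|_{\Gamma,2}\le C\mu^{\frac12+\delta_0},\qquad0<\mu\le1.
\end{equation}
\end{lemma}

\begin{proof}
Write $P=P_\mu$. Suppose first that $T$ has propagation at most $\ell$ and $\|T\|\le1$. We claim that there is a number $c$ with
\begin{equation}\label{avfin}
\|PTP-cP\|_{\Gamma,2}\le Ce^{C\ell}\mu,\qquad 0<\mu\le1.
\end{equation}

Choose a real even Schwartz function $\vartheta$ with $|\vartheta|\le\vartheta(0)=1$, whose Fourier transform is supported in $[-1,1]$. The operator $J=\vartheta(\hL_{n+1}^{1/2})$ is $G$-invariant, has a smooth kernel and has propagation at most one. As $\|(J-1)P\|\le C\mu^2$, replacing $T$ by $JTJ$ changes the left side of (\ref{avfin}) by at most $C\mu^{5/2}$.

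Let $k(x,y)$ be the kernel of $JTJ$ and put $F_b(x)=k(x,xb)$. This is a function on $\Gamma\backslash G$, and it vanishes if $|b|>\ell+2$. Its matrix entries have the form $\langle T(xb\cdot v),x\cdot v'\rangle$, where $v$ and $v'$ are fixed smooth compactly supported forms, namely columns of the kernel of $J$. Since $\|\mathrm{Ad}(b^{-1})\|\le Ce^{|b|}$, differentiation in $x$ gives $\|F_b\|_{C^\nu}\le Ce^{C\ell}$. Write $F_b=F^0_b+F^1_b$, where $F_b^0$ is constant and $F^1_b$ has mean zero. Correspondingly $JTJ=T^0+T^1$. The operator $T^0$ is the average of $x^{-1}JTJx$ over $x\in\Gamma\backslash G$. Hence it is $G$-invariant, and $\|T^0\|\le1$.

By (F2), $\Pi T^0\Pi=m(Q)$ for a bounded function $m$. We compute $\Tr_\Gamma(T^0f(Q))$ in two ways, from the spectral theorem and from the kernels, for arbitrary bounded $f$ supported in $[-1,1]$. This gives
\[
m(\lambda)\tr e_\lambda(1)=\int_G\tr\big(F^0_b\,e_\lambda(b^{-1})\big)\,db
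\]
for almost all $\lambda\in[-1,1]$. By (\ref{sph}) we can take $m$ to be Lipschitz on $[-1,1]$, with constant $Ce^{C\ell}$. Put $c=m(0)$. Then $\|PT^0P-cP\|_{\Gamma,2}\le Ce^{C\ell}\mu^{3/2}$.

It remains to estimate $PT^1P$. The kernel $p(x^{-1}y)$ of $P$ satisfies $p\in L^2(G)$ and $|p(y)|\le C\mu(1+|y|)^2e^{-n|y|}$. At the point $(x,xy)$, the kernels of $T^1P$ and $PT^1$ are
\[
\int_GF^1_b(x)\,p(b^{-1}y)\,db\qquad\text{and}\qquad\int_Gp(yb'^{-1})\,F^1_{b'}(xyb'^{-1})\,db'.
\]
The number $\|PT^1P\|_{\Gamma,2}^2=\Tr_\Gamma((PT^1)^*\,T^1P)$ is the inner product of these two functions of $(x,y)\in\Gamma\backslash G\times G$. The fourfold integral converges absolutely, since $p\in L^2(G)$ and $b,b'$ range over a compact set. We integrate first in $x$ and apply (F3). As $|b|,|b'|\le\ell+2$, polar coordinates in $y$ give
\[
\|PT^1P\|_{\Gamma,2}^2\le Ce^{C\ell}\mu^2\int_0^\infty(1+t)^4e^{-(2n+\kappa)t}\sinh^{2n}(t)\,dt\le Ce^{C\ell}\mu^2.
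\]
This proves (\ref{avfin}). By the Cauchy--Schwarz inequality, $c=c(T)$.

The quotients defining $c(T)$ are linear functionals of norm one. So for quasilocal $T$ the limit exists, and $|c(T)-c(T_\ell)|\le\|T-T_\ell\|$. The left side of (\ref{av}) is then at most $C(e^{C\ell}\mu+e^{-b_0\ell}\mu^{1/2})$. Take $\ell=1+\theta|\ln\mu|$ with $\theta>0$ small.
\end{proof}

Let $z\in\Sigma$ with $\eps=|z|\le1$. Let $c_0\in[C^{-1},C]$ and put $H_0=(Q-c_0z)^{-1}$ on $\cZ$. For $\eps\le\mu\le1$, the spectral theorem and (F2) give
\begin{equation}\label{free}
\begin{gathered}
\|H_0\|\le C\eps^{-1},\qquad\|H_0\|_*\le C\eps^{-1/2},\qquad\|H_0P_1\|_{\Gamma,1}\le C(1+|\ln\eps|),\\
\|H_0(1-P_\mu)\|\le C\mu^{-1},\qquad\|H_0(1-P_\mu)\|_*\le C\mu^{-1/2}.
\end{gathered}
\end{equation}
In the bounds on $\|\cdot\|_*$, the part of the spectrum outside $[-1,1]$ is estimated in operator norm.

\begin{lemma}\label{three}
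Let $T,T',W$ be quasilocal, with $c(W)=0$. There is a $\delta\in(0,\frac12]$ such that
\begin{align}
\|H_0WH_0\|_*&\le C\eps^{\delta-3/2},\label{e1}\\
\|wTH_0WH_0T'w\|&\le C\eps^{\delta-1},\label{e2}\\
\|wTH_0^2T'w\|&\le C\eps^{\delta-1}.\label{e3}
\end{align}
\end{lemma}

\begin{proof}
Let $\delta_0$ be the exponent for $W$ in Lemma \ref{average}. Put $\mu=\eps^{1-\delta_0/2}$, $H'=H_0P_\mu$ and $H''=H_0-H'$. Then
\[
H_0WH_0=H'WH'+H''WH_0+H'WH''.
\]
By (\ref{av}) and (\ref{free}),
\[
\|H_0WH_0\|_*\le C\big(\eps^{-2}\mu^{\frac12+\delta_0}+\mu^{-1}\eps^{-1/2}\big)\le C\eps^{\frac{\delta_0}2-\frac32}.
\]
Also $\|P_\mu WP_\mu\|_{\Gamma,1}\le\|P_\mu WP_\mu\|_{\Gamma,2}\|P_\mu\|_{\Gamma,2}\le C\mu^{1+\delta_0}$. By Lemma \ref{RD}, the left side of (\ref{e2}) is at most
\[
C\big(\|H'WH'\|_{\Gamma,1}+\|H''\|_*\|H_0\|_*\big)\le C\big(\eps^{-2}\mu^{1+\delta_0}+(\mu\eps)^{-1/2}\big)\le C\eps^{\frac{\delta_0}4-1}.
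\]

For (\ref{e3}), let $1_\ell$ be the characteristic function of $\{r\le\ell\}$. Replace $T,T',w$ by $T_\ell,T'_\ell,w1_\ell$. We have $w(1-1_\ell)\le e^{-a\ell/8}w^{1/2}$. By Lemma \ref{RD} and (\ref{free}), the error is at most $C(e^{-b_0\ell}+e^{-a\ell/8})\eps^{-1}$. The remaining operator has norm at most $C\|1_{2\ell}H_0^21_{2\ell}\|$. Now $\|H_0^2(1-P_1)\|\le C$, and the kernel of $H_0^2P_1$ is
\[
e_0\int_{-1}^1\frac{d\lambda}{(\lambda-c_0z)^2}+\int_{-1}^1\frac{e_\lambda-e_0}{(\lambda-c_0z)^2}\,d\lambda.
\]
The first integral equals $-2/(1-c_0^2z^2)$, which is bounded on $\Sigma$. By (\ref{sph}), the second is at most $C(1+|\ln\eps|)$, uniformly on $G$. The ball of radius $2\ell$ has volume at most $Ce^{4n\ell}$. Hence $\|1_{2\ell}H_0^21_{2\ell}\|\le Ce^{4n\ell}(1+|\ln\eps|)$. The choice $\ell=1+|\ln\eps|/(8n)$ gives (\ref{e3}).
\end{proof}

We now take a $\Lambda$-copy $M$, with $h$ and $B$ as in (\ref{B}), and transport its signature operator $\hS$ to $X$. The space $\cZ$ does not depend on the metric. Let $\Pi_h$ be the $h$-orthogonal projection onto it. By the Hodge decomposition $\Pi_h$ commutes with $\hS$, and $\hS$ restricts to $Q_h=d\tau_h$ on $\cZ$.

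By (F1), the reduced $L^2$-cohomology of $X$ vanishes, and $\|du\|\ge\dist(u,\Ker d)$ in every degree other than $n$. These properties persist for $h$, the second up to a constant. Hence $\hS^2\ge C^{-1}$ on $\Ker\Pi_h$, and
\begin{equation}\label{gap}
\|R(1-\Pi_h)\|\le C,\qquad z\in\Sigma.
\end{equation}

\begin{lemma}\label{proj}
The projections $\Pi_h$ and $\Pi$ on $(n+1)$-forms are quasilocal, with constants depending only on $M_0$ and $\Lambda$.
\end{lemma}

\begin{proof}
We work on $\hM$ with its own metric. On $(n+1)$-forms, $d^*d$ has kernel $\cZ$ and is at least $C^{-1}$ on the orthogonal complement. So $\|e^{-td^*d}-\Pi_h\|\le e^{-t/C}$. The symmetric first-order operator $(u,v)\mapsto(d^*v,du)$ on $\Omega^{n+1}\oplus\Omega^{n+2}$ is essentially self-adjoint and has propagation speed at most one; ellipticity is not needed for this \cite{Chernoff}. Thus $\cos(\xi\sqrt{d^*d})$ has propagation at most $|\xi|$. Truncating
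\[
e^{-td^*d}=\frac1{\sqrt{4\pi t}}\int_\R e^{-\xi^2/4t}\cos\big(\xi\sqrt{d^*d}\big)\,d\xi
\]
to $|\xi|\le t$ makes an error of at most $e^{-t/4}$. The truncated operator has propagation at most $\Lambda t$ on $X$. The statement about $\Pi$ is the case $h=h_0$.
\end{proof}

On $(n+1)$-forms put $L=\Pi_hB^{-1}$. It is quasilocal by Lemma \ref{proj}. For $v\in\cZ$ we have $\langle BLu,v\rangle=\langle u,v\rangle$. So $L$ is the inverse of the positive operator $B_\cZ=\Pi B|_\cZ$, extended by zero. In particular $C^{-1}\Pi\le L\le C\Pi$. We take
\[
c_0=c(L)\in[C^{-1},C],\qquad W=L-c_0\Pi.
\]
Then $W$ is quasilocal and $c(W)=0$.

The operator $d\tau_{h_0}$ vanishes on the $(n+1)$-forms orthogonal to $\cZ$. Hence (\ref{B}) gives $Q_h=QB_\cZ$, with equality of domains. Therefore $Q_h-z=(Q-zL)B_\cZ$. It follows that $H=(Q-zL)^{-1}$ exists on $\cZ$, that $\|H\|\le C\eps^{-1}$, and that
\begin{equation}\label{RH}
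R\,\Pi_h=LHLB.
\end{equation}
The resolvent identity is $H-H_0=zHWH_0=zH_0WH$. Substituting $H=(1+zHW)H_0$ into its two right-hand sides gives
\begin{equation}\label{second}
H-H_0=z(1+zHW)\,H_0WH_0=zH_0\,W(1+zHW)\,H_0.
\end{equation}
Note that $\|1+zHW\|\le C$, although $W$ need not be small.

By Lemma \ref{RD} and (\ref{free}), $\|wLH_0LBw\|\le C(1+|\ln\eps|)$. The last expression in (\ref{second}) gives
\[
\|wL(H-H_0)LBw\|\le C\eps\|H_0\|_*^2\le C.
\]
Together with (\ref{gap}) and (\ref{RH}), this proves the first inequality in (\ref{reg}).

The middle expression in (\ref{second}) and (\ref{e1}) give $\|H-H_0\|_*\le C\eps^{\delta-1/2}$. Thus
\[
\|R-LH_0LB\|_*\le C\eps^{\delta-1/2},\qquad\|R\|_*\le C\eps^{-1/2}.
\]
Let $\|A\|\le1$ and put $A'=LBAL$. Only the block of $A$ acting on $(n+1)$-forms enters, and $A'$ is quasilocal. By Lemma \ref{RD},
\[
\|wRARw-wLH_0A'H_0LBw\|\le C\eps^{\delta-1}.
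\]
Finally, write $A'=(A'-c(A')\Pi)+c(A')\Pi$. Apply (\ref{e2}) to the first summand and (\ref{e3}) to the second, with $T=L$ and $T'=LB$. After decreasing $\delta$ we obtain $\|wRARw\|\le C\eps^{\delta-1}$. All quasilocality constants were bounded in terms of $M_0$ and $\Lambda$, so $C$ and $\delta$ are uniform over $\Lambda$-copies.\qed

\section{Proof of Proposition \ref{inv}}

By hypothesis, (\ref{decay}) holds for $D=S$, uniformly over the $\Lambda$-copies of $M_0$. Each degree $p$ either occurs in $E$ or is carried into $E$ by $\tau$. Hence for every smooth endomorphism $A$ of $\Lambda^pT^*M$,
\begin{equation}\label{heat}
\big|\Trg\big(Ae^{-t\hL_p}\big)\big|\le C\|A\|\min(t^{1/2},t^{-\delta'/2}).
\end{equation}
We also have $|\eta_\cg(s)|\le C\min(1,s^{-1-\delta'})$. This proves the vanishing of $b_{p,\cg}(M)$ and the convergence of (\ref{tor}) and (\ref{eta}).

Suppose first that $M=(M_0,h_1)$ for a smooth metric $h_1$. The metrics $h_u=(1-u)h_0+uh_1$, $u\in[0,1]$, give $\Lambda$-copies for a single $\Lambda$. Put $A_u=*^{-1}\frac{d*}{du}$. At finite times, Duhamel's formula gives the variation formulas \cite[Section 2]{Lott}
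\begin{align}
\frac d{du}\cT_\cg(t)&=t\frac d{dt}\sum_p(-1)^p\Trg\big(A_ue^{-t\hL_p}\big),\label{v1}\\
\frac d{du}\eta_\cg(s)&=\frac d{ds}\Trg\Big(s\frac{d\hS}{du}e^{-s^2\hS^2}\Big).\label{v2}
\end{align}
Let $\pi$ be the projection of $E$ onto degree $n+1$. The heat operator preserves degrees, so only the degree-preserving part of $\frac{d\hS}{du}$ contributes to (\ref{v2}). The degree-preserving part of $S$ is $\pi S\pi=d\tau\pi$, whose derivative is $\pi S\pi A_u$. Thus the trace in (\ref{v2}) equals $\Trg(\pi A_u\,s\hS e^{-s^2\hS^2})$. Integrate (\ref{v1}) against $du\,dt/t$ and (\ref{v2}) against $du\,ds$, over $[0,1]\times[T^{-1},T]$. By (\ref{heat}) and (\ref{decay}), the boundary terms tend to zero as $T\to\infty$, uniformly in $u$. So $h_0$ and $h_1$ have the same invariants.

Now let $M$ be any $\Lambda$-copy and let $h$ be the corresponding measurable metric on $M_0$. By mollifying $h$, choose smooth metrics $h_k$, $k\ge1$, which converge to $h$ almost everywhere and give $2\Lambda$-copies. Each $h_k$ has the same invariants as $h_0$. The bound (\ref{decay}) is uniform in $k$. By dominated convergence, it suffices to show that the traces in (\ref{decay}) for $h_k$ converge to those for $h$, when $s$ is fixed and $A$ is the projection onto a degree. By (\ref{contour}) and the uniform bound (\ref{thetabound}), it suffices in turn to prove that $\Theta_k(z)\to\Theta(z)$ for each $z\in\Sigma$.

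Here a subscript $k$ refers to $h_k$, and objects without a subscript refer to $h$. All the operators act on one space of $L^2$-forms on $X$, with uniformly equivalent inner products, and traces do not depend on the inner product. The endomorphisms $B_k$ and $\tau_k$ converge boundedly and almost everywhere. Hence they and their adjoints converge strongly.

\begin{lemma}\label{conv}
For fixed $z\in\Sigma$, we have $R_k\to R$ weakly and $wR_k\to wR$ in norm.
\end{lemma}

\begin{proof}
Let $f_k\to f$ weakly, and put $u_k=R_kf_k$ and $u=Rf$. Since $\|\hS_kv\|_k^2=\|dv\|_k^2+\|d\tau_kv\|_k^2$, the forms $u_k$, $du_k$ and $d\tau_ku_k$ are bounded in $L^2$. Suppose that $u_k\to u'$ weakly along a subsequence. Then $\tau_ku_k\to\tau u'$ weakly. The graph of $d$ is weakly closed, so $d\tau_ku_k\to d\tau u'$ and $\tau_kdu_k\to\tau du'$ weakly. Thus $u'\in\Dom(\hS)$ and $(\hS-z)u'=f$. It follows that $u_k\to u$ weakly.

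We show that the convergence is locally strong, by the div-curl argument of Murat and Tartar \cite{Murat}. Let $\psi$ be a smooth function supported in a small ball of $X$, which we identify with a ball in $M_0$. The forms $v_k=\psi(u_k-u)$ tend weakly to zero, and $dv_k$ is bounded. Write $v_k=d\alpha_k+\beta_k$, with $\alpha_k$ coexact and $\beta_k$ coclosed on $(M_0,h_0)$. Then $\alpha_k$ and $\beta_k$ are bounded in $H^1$ and tend weakly to zero. By Rellich's lemma they tend to zero in $L^2$. We have
\[
\|v_k\|_k^2=\langle\alpha_k,\tau_kd\tau_k(\psi u_k)\rangle_k+\langle\beta_k,\psi u_k\rangle_k-\langle v_k,B_k\psi u\rangle_{h_0},
\]
and each term tends to zero.

Since $w$ vanishes at infinity, we conclude that $wR_kf_k\to wRf$ in $L^2$. By Lemma \ref{schatten} the operator $wR$ is compact, so $wRf_k\to wRf$ as well. This applies along any subsequence, and every sequence of unit vectors has a weakly convergent subsequence. Hence $\|wR_k-wR\|\to0$.
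\end{proof}

By Lemma \ref{conv}, $w^2R_kw^2\to w^2Rw^2$ in norm. By (\ref{sq}) this sequence is bounded in $\|\cdot\|_q$. As $N>q$, it converges in $\|\cdot\|_N$. The other factors in (\ref{Y}) are $w^{-4}(\tau_k\circ d\phi_j\wedge{}+d\phi_j\wedge\tau_k)$, which converge boundedly and almost everywhere. Therefore $Y_{i,k}\to Y_i$ in trace norm. By Lemma \ref{conv} again, the operators $w^2R_k\chi_iAR_kUw^2$ are uniformly bounded and converge weakly to $w^2R\chi_iARUw^2$. Formula (\ref{theta}) now gives $\Theta_k(z)\to\Theta(z)$.\qed

\section{Proofs of Propositions \ref{main} and \ref{density}}\label{smain}

We use Sullivan's theorem that a homeomorphism between closed smooth manifolds of dimension other than four is isotopic to a bi-Lipschitz homeomorphism \cite{Sullivan,TV}. Homotopic maps pull back isomorphic covers and induce the same map on conjugacy classes.

Consider the homotopy equivalence $M\to M_0$ of Proposition \ref{main}. If $2n+1\ge5$, it is homotopic to a homeomorphism by the theorem of Farrell and Jones \cite{FJ1}. If $2n+1=3$, then $M$ is irreducible by the sphere theorem and Perelman's solution of the Poincar\'e conjecture \cite{MT}. The map is then homotopic to a diffeomorphism, by \cite{GMT} and Mostow rigidity. In either case $M$ is a $\Lambda$-copy of $M_0$ for some $\Lambda$. Proposition \ref{main} follows from Propositions \ref{loc}, \ref{res} and \ref{inv}.

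For Proposition \ref{density}, we take $M$ itself as the reference manifold $M_0$. We may assume that $\alpha<2$. Put $P=1_{[-1,1]}(\hD)$ and let $z\in\Sigma$ with $\eps=|z|\le1$. Then $\|R(1-P)\|\le C$. Since $\cN_D(\lambda)\le C\lambda^\alpha$ on $[0,1]$,
\[
\|RP\|_{\Gamma,1}\le C\int_0^1\frac{d\cN_D(\lambda)}{\lambda+\eps}\le C,\qquad
\|RP\|_{\Gamma,2}^2\le C\int_0^1\frac{d\cN_D(\lambda)}{(\lambda+\eps)^2}\le C\eps^{\alpha-2}.
\]
By Lemma \ref{RD}, $\|wRw\|\le C$ and $\|wRARw\|\le C\|A\|\eps^{\alpha-2}$. So $D$ is $(C,\alpha-1)$-regular, and part 1 follows from Proposition \ref{loc}. If $D=S$, then by (\ref{GS}) the same argument applies uniformly to all $\Lambda$-copies of $M$. Thus $\hM$ is uniformly regular. Part 2 follows from Proposition \ref{inv} and Sullivan's theorem.\qed

\medskip\noindent
\textbf{Remark.} For the hyperbolic metric, the delocalized heat traces are $O(t^{-1/2})$ \cite{Fried,Lott}. Our proof gives a smaller exponent, which depends on the bi-Lipschitz constant. We do not know whether the exponent $\frac12$ is valid for all metrics.

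\section{Examples}\label{examples}

\noindent
Proposition \ref{main}: In dimension seven there are a closed hyperbolic manifold $M_0$ and an exotic sphere whose connected sum $M$ is not diffeomorphic to $M_0$ \cite{FJ2}. By Mostow rigidity, $M$ has no hyperbolic metric. Nevertheless, the delocalized $L^2$-analytic torsion of any metric on $M$ determines the marked length spectrum of $M_0$. By (F1) and (F2), $\cN_S(\lambda)$ is comparable to $\lambda$ near zero for every odd-dimensional $M_0$. So Proposition \ref{main} is not a case of Proposition \ref{density}.

\medskip\noindent
Proposition \ref{density}.1: Let $M$ be a closed hyperbolic surface and let $\hM$ be the hyperbolic plane. The spectrum of $d+d^*$ on $\hM$ is $\{0\}\cup\{|\lambda|\ge\frac12\}$. In terms of $\lambda^2=\frac14+\xi^2$, the density of the continuous part is a multiple of $\xi\tanh(\pi\xi)\,d\xi$. Hence the operator $D_0=d+d^*-\frac12$ has $\cN_{D_0}(\lambda)$ comparable to $\lambda^{3/2}$ near zero. By the min-max principle the same holds for $D=AD_0A$, where $A$ is any smooth invertible self-adjoint bundle endomorphism. These operators have no gap at zero and are in general not locally homogeneous. Their delocalized eta invariants converge for all $g\ne e$.

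\medskip\noindent
Proposition \ref{density}.2: Let $\Gamma$ be the fundamental group of a closed hyperbolic $7$-manifold. By (F1), its unreduced $l^2$-homology vanishes in degrees $0$, $1$ and $2$. By \cite{HRS}, $\Gamma$ is then the fundamental group of a closed odd-dimensional manifold whose lifted Laplacian is invertible in all degrees. Such a manifold satisfies the hypothesis for every $\alpha$.

\end{document}
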